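\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sJ}{\mathsf J}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\defi}[1]{\textsf{#1}}

\title{Where do the rows of a Betti table begin and end?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
For a smooth complex projective variety under increasingly positive embeddings, we determine to first order where the rows of the Betti table begin and end. The answer is the least degree of a subscheme carrying a suitable cohomology class. For Veronese embeddings of large degree we find the beginning of each row exactly, as conjectured by Ein and Lazarsfeld.
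\end{abstract}

\section{Introduction}\label{sec:intro}

Take a smooth surface $X\subseteq\PP^3$ of degree $13$ and re-embed it by forms of large degree $d$. For how many steps is the resolution of its ideal linear? General theory guarantees about $d$ steps \cite{EL93}. We will show that the answer is about $13d$ when $X$ is very general, and about $3d$ when $X$ is the Fermat surface. Here $13$ and $3$ are the least degrees of curves of positive arithmetic genus on these surfaces. A rule of this kind governs the rows of the Betti table of every smooth variety.

Let $X$ be a smooth complex projective variety of dimension $n\geq2$. Fix line bundles $A,B,P$ with $A$ ample, and set $L_d=A^{d}\otimes P$ and $r_d=h^0(L_d)-1$. Let $K_{p,q}(X,B;L_d)$ be the space of minimal $p$-th syzygies of degree $p+q$ of $\bigoplus_t H^0(B\otimes L_d^t)$ over $\Sym H^0(L_d)$. Its dimension is the entry in column $p$ and row $q$ of the Betti table. Ein and Lazarsfeld \cite{EL12} discovered that almost all entries of rows $1,\dots,n$ are nonzero when $d\gg0$. Park \cite{Par22,Par25} proved that the nonzero entries of row $q$ form an interval
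\[
c_q(d)\leq p\leq r_d-c'_q(d).
\]
He showed that $c_q(d)$ has order of magnitude $d^{q-1}$, and that $c'_q(d)$ has order of magnitude $d^{n-q}$ if $q=1$ or $H^{q-1}(X,B)=0$. In the other cases $c'_q(d)$ is bounded. Erman \cite{Erm25} estimates the size of the total Betti numbers. We determine the leading terms of $c_q(d)$ and $c'_q(d)$.

For $1\leq h\leq n-1$ and a subspace $\Gamma\subseteq H^h(X,B)$, define
\[
\gamma_h(B,\Gamma)=\min\bigl\{A^h\cdot[Y] \;:\; \dim Y=h,\ \ \Gamma\to H^h(Y,B|_Y)\text{ is not surjective}\bigr\}.
\]
Here $Y$ runs over closed subschemes of $X$, which may be reducible or nonreduced. Complete intersections of large degree satisfy the condition, so the minimum exists. Write $\gamma_h(B)$ when $\Gamma=0$ and $\gamma'_h(B)$ when $\Gamma=H^h(X,B)$.

\begin{thm}\label{thm:varieties}
As $d\to\infty$, the following hold.
\begin{enumerate}[\rm(1)]
\item If $2\leq q\leq n$, then
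\[
c_q(d)=\frac{\gamma_{q-1}(B)}{(q-1)!}\,d^{q-1}+o(d^{q-1}).
\]
\item If $1\leq q\leq n-1$, and either $q=1$ or $H^{q-1}(X,B)=0$, then
\[
c'_q(d)=\frac{\gamma'_{n-q}(\omega_X\otimes B^{-1})}{(n-q)!}\,d^{n-q}+o(d^{n-q}).
\]
\end{enumerate}
\end{thm}

This covers every endpoint that grows with $d$. Recall that $L_d$ satisfies \defi{property $N_p$} if it is projectively normal and $K_{i,q}(X,\cO_X;L_d)=0$ for $i\leq p$ and $q\geq2$.

\begin{cor}\label{cor:Np}
Let $B=\cO_X$.
\begin{enumerate}[\rm(1)]
\item The largest $p$ for which $L_d$ satisfies $N_p$ is $\gamma d+o(d)$, where $\gamma$ is the least $A$-degree of a one-dimensional subscheme $C\subseteq X$ with $H^1(\cO_C)\neq0$.
\item The linear strand has length $r_d-\gamma'd^{n-1}/(n-1)!+o(d^{n-1})$, where $\gamma'$ is the least $A$-degree of a divisor that moves in a pencil.
\end{enumerate}
\end{cor}

On projective space we can remove the error term at the beginning of each row.

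\begin{thm}\label{thm:mainPn}
Fix $b\geq0$ and $2\leq q\leq n$. For all sufficiently large $d$, the least $p$ with $K_{p,q}(\PP^n,\cO(b);\cO(d))\neq0$ is
\[
\binom{d+q}{q}-\binom{d-b-1}{q}-q.
\]
\end{thm}

\begin{example}
For $n\geq3$ and $d\gg0$, row $3$ of the Betti table of the $d$-uple embedding of $\PP^n$ begins exactly in column $2d^2-1$. The subscheme responsible is a quartic surface in a $\PP^3$.
\end{example}

Both theorems come from one statement about kernel bundles. Put $V_d=H^0(L_d)$ and $M_d=\ker(V_d\otimes\cO_X\to L_d)$.

\begin{thm}\label{thm:main}
Let $1\leq h\leq n-1$ and $\Gamma\subseteq H^h(X,B)$. The least $m$ for which
\[
\Gamma\otimes\textstyle\bigwedge^mV_d\longrightarrow H^h\bigl(X,B\otimes L_d\otimes\bigwedge^{m-1}M_d\bigr)
\]
is not surjective equals $\gamma_h(B,\Gamma)\,d^h/h!+o(d^h)$.
\end{thm}

The proof treats a syzygy as a distribution on configurations of $m$ points of $X$. If we multiply as many factors as possible by a generic linear form, the remaining points lie on the hyperplane. A key lemma, proved with Bott's theorem, allows us to discard those points and also to restrict the syzygy to the hyperplane. After many such steps we find a bounded grid of hyperplanes whose cells contain few points on average. These points fail to impose independent conditions on an adjoint linear system. A Cayley--Bacharach argument then places them on an $h$-dimensional subscheme, and Green's linear syzygy theorem bounds its degree.

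\medskip

How does this compare with earlier work? That special subschemes produce syzygies goes back to Green and Lazarsfeld \cite[Appendix]{Gre84} and underlies \cite{EL12}. Our contribution is the converse. For curves of large degree, the model for such a converse is the gonality theorem \cite{EL15}, and Corollary~\ref{cor:Np}(2) is a first-order analogue of it in higher dimension. Sharp forms of Corollary~\ref{cor:Np}(1) were known for special surfaces, such as anticanonical rational surfaces \cite{GP01} and K3 surfaces \cite{AF11}; see \cite{KL19} for abelian surfaces. For arbitrary varieties we know of nothing sharper than Park's orders of magnitude.

Ein and Lazarsfeld proved the nonvanishing in Theorem~\ref{thm:mainPn} and conjectured that it is optimal for $d\geq b+q+1$ \cite[\S7]{EL12}; see also \cite{EEL16}. The case $q=2$, $b=0$ of their conjecture is due to Ottaviani and Paoletti \cite{OP01}, and the case $q=n$ follows from Green's work by duality. We do not prove the whole conjecture. Our bound on $d$ is not effective, and we locate the other end of each row only to first order.

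Several of our tools are borrowed. Lemma~\ref{keyLemma}(1) is a form of Park's vanishing theorem \cite{Par22} with linear dependence on the twist. The description of tensor powers of $M_d$ on products of $X$ is due to Green \cite{Gre84b} and Inamdar \cite{Ina97}. The passage from syzygies to a single zero-cycle follows \cite{EL15,ELY16}. Removing one hyperplane at a time is modeled on Hirschowitz's method of Horace \cite{Hir85}.

We set up notation in \S\ref{sec:background} and prove the key lemma in \S\ref{sec:key}. In \S\ref{sec:grids} we construct the grid and the subscheme. The main results are proved in \S\ref{sec:proofs}, and \S\ref{sec:examples} contains examples.

\section{Background on kernel bundles}\label{sec:background}

For $d\gg0$ and $q\geq2$ we have \cite[\S3]{EL12}
\begin{equation}\label{eq:koszul}
K_{p,q}(X,B;L_d)=H^{q-1}\bigl(B\otimes L_d\otimes\textstyle\bigwedge^{p+q-1}M_d\bigr).
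\end{equation}
For $q=1$, one divides the right side by the image of $H^0(B)\otimes\bigwedge^{p+1}V_d$.

Replacing $A$ by a power and treating the residue classes of $d$ separately, we may assume that $A$ is very ample. We write $X\subseteq\PP^N$ and $\cF(t)=\cF\otimes A^t$, and let $S$ be the coordinate ring of $\PP^N$. We extend the ground field freely, and this does not change the constants attached to a sheaf. A linear form is \defi{generic} if its coefficients are algebraically independent over the field of definition of the data already chosen.

Given degrees $d_1,\dots,d_m\gg0$ and a set $I\subseteq\{1,\dots,m\}$ of \defi{active} factors, put
\[
\mathbf V=\bigotimes_iV_{d_i},\qquad
\cQ_I=(\mathbf V\otimes\cO_X)\Big/\Bigl(\bigotimes_{i\in I}M_{d_i}\otimes\bigotimes_{i\notin I}V_{d_i}\Bigr).
\]
We write $\cQ$ if all factors are active. For $i\in I$ there is an exact sequence of vector bundles
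\begin{equation}\label{eq:drop}
0\to L_{d_i}\otimes\cM'\to\cQ_I\to\cQ_{I\setminus i}\to0,
\end{equation}
where $\cM'$ is a direct sum of copies of $\bigotimes_{i'\in I\setminus i}M_{d_{i'}}$.

A \defi{class of level $h$} on a coherent sheaf $\cF$ is a linear functional $\phi$ on $H^h(\cF\otimes\cQ_I)$. It \defi{kills} $\Gamma\subseteq H^h(\cF)$ if it vanishes on the image of $\Gamma\otimes\mathbf V$. It is \defi{alternating} in a set of factors if they have equal degrees and their permutations act by the sign. When all $d_i=d$, the alternating part of $\cQ$ is $L_d\otimes\bigwedge^{m-1}M_d$. Thus Theorem~\ref{thm:main} concerns alternating classes that kill $\Gamma$.

For a form $f\in S$, let $f^{(i)}\phi$ be the composite of $\phi$ with multiplication by $f$ on the $i$-th factor. This lowers $d_i$ by $\deg f$. We put $f^T=\prod_{i\in T}f^{(i)}$. Multiplication on $\cF$ gives a class $f^{(0)}\phi$ on $\cF(-\deg f)$. All these operators commute.

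Let $\cZ\subseteq X\times X^m$ be defined by the product of the ideals of the diagonals $x=y_i$. These ideals are flat over the first factor, so the K\"unneth formula gives
\begin{equation}\label{eq:Z}
H^0(X,\cF\otimes\cQ)=H^0\bigl(\cZ,\cF\boxtimes L_{d_1}\boxtimes\cdots\boxtimes L_{d_m}\bigr).
\end{equation}

Finally, a linear map $V\otimes W\to W'$ induces a Koszul differential
\[
\partial:\textstyle\bigwedge^mV^*\otimes W\to\bigwedge^{m+1}V^*\otimes W'.
\]
Suppose that $\dim\operatorname{Supp}\cF\leq h$, so that $H^h$ is right exact. The presentation $\bigwedge^{m+1}V_d\otimes L_d^{-1}\to\bigwedge^mV_d\otimes\cO_X$ of $L_d\otimes\bigwedge^{m-1}M_d$ then shows that
\begin{equation}\label{eq:top}
\{\text{alternating classes of level $h$ on }\cF\}=\ker\partial,
\end{equation}
where $V=V_d$, $W=H^h(\cF)^*$ and $W'=H^h(\cF\otimes L_d^{-1})^*$.

\begin{thm}[Green]\label{thm:green}
Let $V,W,W'$ be finite-dimensional over an algebraically closed field. If $\ker\partial\neq0$, then $\dim(V\cdot w)<m+\dim W$ for some nonzero $w\in W$.
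\end{thm}

Indeed, $\ker\partial$ is the term of homological degree $\dim V-m$ in the linear strand of the $\Sym V$-module $W\oplus W'$. By \cite{Gre99} (see \cite[Theorem 7.1]{Eis05}), that degree is at most the larger of $\dim W-1$ and $\dim\{v\otimes w:vw=0\}$. The latter is at most $\dim V-\min_{w\neq0}\dim(Vw)+\dim W-1$.

\section{Syzygies and generic hyperplanes}\label{sec:key}

\begin{lemma}\label{keyLemma}
For every coherent sheaf $\cF$ on $X$ there is a constant $c$ with the following properties. Let $h\geq1$ and $t,D\geq c$, and let $\cM=\bigotimes_{i=1}^mM_{d_i}$ with all $d_i\geq D$.
\begin{enumerate}[\rm(1)]
\item If $cm<tD^{h-1}$, then $H^h(\cF(t)\otimes\cM)=0$.
\item Let $\rho(\ell)$ be a functional on $H^h(\cF(t)\otimes\cM)$ depending polynomially, with degree at most $\tau$, on a linear form $\ell$. If $c(m+\tau)<tD^h$ and $\ell^{(0)}\rho(\ell)=0$ for all $\ell$, then $\rho=0$.
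\end{enumerate}
\end{lemma}

\begin{proof}
First take $X=\PP^N$, $L_d=\cO(d)$, $\cF=\cO$ and $t\geq0$. Let $\check\PP$ be the projective space of linear forms, $\mathcal U=(S_1\otimes\cO)/\cO(-1)$ its quotient bundle, and $\pi:\cH\to\check\PP$ the universal hyperplane. We claim the following.

\smallskip
$(*)$ \emph{If $u\geq1$ and there is a nonzero map $R^u\pi_*(\cM(t)|_\cH)\to\cO_{\check\PP}(\tau)$, then some subset $J$ of the factors satisfies}
\[
H^u\Bigl(\PP^{N-1},\bigotimes_{i\in J}M_{d_i}\otimes\cO(t)\Bigr)\neq0\qquad\text{and}\qquad D|J|\leq N(\tau+m).
\]

The bundle $M_{d_i}|_\cH$ is an extension of the relative kernel bundle $M_{\cH,d_i}$ by $S_{d_i-1}\otimes\pi^*\cO(-1)$, and the extension splits locally on $\check\PP$. So the direct image is filtered by copies of the sheaves $\mathcal R_J(|J|-m)$, where $\mathcal R_J=R^u\pi_*(\bigotimes_JM_{\cH,d_i}\otimes\cO(t))$. One of these has a nonzero map to $\cO(\tau)$. Replace each $M_{\cH,d_i}$ by the complex $\Sym^{d_i}\mathcal U\to\cO(d_i)$. This shows that $\mathcal R_J$ is a sum of Schur functors $\mathbb S_\lambda\mathcal U$ with $|\lambda|=t+\sum_Jd_i$. By Bott's theorem \cite[\S4.1]{Wey03}, a nonzero map $\mathbb S_\lambda\mathcal U\to\cO(\tau')$ forces $\lambda_1\leq\tau'$. Hence $|\lambda|\leq N\tau'$, which proves $(*)$.

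Next we show, by induction on $h$ and for all $N$, that
\begin{equation}\label{eq:crude}
H^h(\PP^N,\cM(t))\neq0\quad\Longrightarrow\quad m\geq(t+1)(D/N)^{h-1}.
\end{equation}
Each $M_{d_i}$ is $1$-regular, so $\cM$ is $m$-regular \cite[Proposition 1.8.9]{Laz04}. For $h=1$ this gives $m\geq t+2$. For $h\geq2$, increase $t$ until $H^h(\cM(t+1))=0$. Then the connecting map
\[
R^{h-1}\pi_*(\cM(t+1)|_\cH)\to H^h(\cM(t))\otimes\cO(-1)
\]
is surjective. Now $(*)$ and the induction hypothesis give \eqref{eq:crude}.

For (2), we may assume that $\rho$ is homogeneous of degree $\tau$, and that $m+\tau<t(D/N)^h$. By \eqref{eq:crude}, $H^{h+1}(\cM(t-1))=0$. So $R^h\pi_*(\cM(t)|_\cH)$ is the cokernel of multiplication by $\ell$, and $\rho$ defines a map from it to $\cO(\tau)$. If $\rho\neq0$, then $(*)$ and \eqref{eq:crude} give $m+\tau\geq(t+1)(D/N)^h$, a contradiction.

Now let $X$ and $\cF$ be arbitrary. Choose a finite locally free resolution of $P$ on $X$ whose terms in homological degree at most $n$ are sums of bundles $\cO_X(-a)$. For $d\gg0$, twisting by $d$ and taking kernels of evaluation gives a resolution of $M_d$. Its terms in degree at most $n$ are direct summands of sums of bundles $M^{\PP^N}_{d-a}|_X$, with $a$ bounded. Tensor these resolutions together, and resolve $\cF$ by sums of line bundles on $\PP^N$. By \eqref{eq:crude}, the cohomology of the relevant terms vanishes in degrees $\geq h$ in case (1), and in degrees $\geq h+1$ in case (2). This proves (1). In case (2), it shows that $H^h(\cF(t)\otimes\cM)$ is a quotient of a sum of groups
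\[
H^h\Bigl(\PP^N,\cO(t-a)\otimes\bigotimes M^{\PP^N}_{d_i-a_i}\Bigr),
\]
compatibly with multiplication by $\ell$. So (2) follows from the case already treated.
\end{proof}

From now on our data depend on $d$, which runs through an infinite set. We call them \defi{in range at level $h\geq1$} if there are constants $C,\epsilon>0$ such that $|I|\leq Cd^h$ and $d_i\geq\epsilon d$ for $i\in I$. Lemma~\ref{keyLemma}(1) and \eqref{eq:drop} then give the following for $d\gg0$:
\begin{enumerate}[(V1)]
\item $H^u(\cF\otimes\cQ_I)=0$ for $u>h$;
\item $H^h(\cF\otimes\cQ_I)\to H^h(\cF\otimes\cQ_{I'})$ is surjective for $I'\subseteq I$;
\item $H^h(\cF(t)\otimes\cQ_I)=0$ for $t\geq c$.
\end{enumerate}
For (V3), use that $H^h(\cF(t))$ and $H^{h+1}(\cF(t)\otimes\bigotimes_IM_{d_i})$ vanish. The constant $c$ and the lower bound on $d$ depend only on $\cF$, $C$ and $\epsilon$. By (V2), we may identify a class having active set $I'$ with its pullback to $\cQ_I$.

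\begin{lemma}[Lowering]\label{lem:lower}
Let $\phi\neq0$ be a class of level $h\geq1$ in range, and let $\ell$ be generic. Let $T\subseteq I$ be maximal such that $\ell^T\phi\neq0$. For $d\gg0$, the class $\ell^T\phi$ is pulled back from a class with active set $T$.
\end{lemma}

\begin{proof}
For $i\in I\setminus T$ we have $\ell^{(i)}\ell^T\phi=0$. Let $\rho(\ell)$ be the restriction of $\ell^T\phi$ to the term $H^h(\cF\otimes L_{d_i}\otimes\cM')$ coming from \eqref{eq:drop}. On this term $\ell^{(i)}$ acts as $\ell^{(0)}$, and $\rho$ has degree $|T|=O(d^h)$ in $\ell$. Lemma~\ref{keyLemma}(2), applied to $\cF\otimes P$ with $t=d_i$, gives $\rho=0$. By (V2), the class descends to $\cQ_{I\setminus i}$. Repeat this for each $i\in I\setminus T$.
\end{proof}

Now let $\phi$ be a class of level $h\geq1$ on $\cF$, with active set $I=J\sqcup E$. Let $s=\ell_1\cdots\ell_e$ be a product of generic linear forms. Put $\cF'=\cF(e)/s\cF$, and write $\delta$ for the connecting maps of
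\[
0\to\cF\xrightarrow{\ s\ }\cF(e)\to\cF'\to0.
\]
Along $s=0$, the subspace $sV_{d_i-e}$ lies in every fiber of $M_{d_i}$. So multiplication by $s^E$ factors as $\cF'\otimes\cQ_I\xrightarrow{\pi}\cF'\otimes\cQ_J\to\cF'\otimes\cQ_I$, where $\pi$ is the projection. Composing the second map with $\phi\circ\delta$, we get a class $\psi$ of level $h-1$ on $\cF'$, with active set $J$, such that
\begin{equation}\label{eq:restrict}
\psi\circ\pi=(s^E\phi)\circ\delta.
\end{equation}
If $\phi$ kills $\Gamma$, then $\psi$ kills $\delta^{-1}\Gamma$. If $\phi$ is alternating in a subset of $J$, so is $\psi$.

\begin{lemma}[Restricting]\label{lem:restrict}
Let $F$ be a multihomogeneous operator that acts on $\cF$ with degree $t$ and on the factors in $J$. Assume that its coefficients are polynomials of degree $O(d^h)$ in $\ell_1,\dots,\ell_e$, and that $Fs^E\phi$ is in range at level $h$. If $e\geq t+c$, with $c$ as in {\rm(V3)}, then for $d\gg0$,
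\[
F\psi=0\iff Fs^E\phi=0.
\]
\end{lemma}

\begin{proof}
By (V3), the map $\delta$ onto $H^h(\cF(-t)\otimes\cQ_I)$ is surjective. So \eqref{eq:restrict} gives the forward implication.

Conversely, suppose that $Fs^E\phi=0$, so that $F\psi\circ\pi=0$. We work over the polynomial ring in the coefficients of the $\ell_a$. All our maps are graded over this ring, and $F\psi$ has degree $O(d^h)$. We activate the factors of $E$ one at a time. It suffices to show that if the pullback of $F\psi$ to $\cQ_{I'\cup i}$ is zero, then so is its pullback to $\cQ_{I'}$.

By (V1) and (V3), $H^h(\cF'(-t)\otimes\cQ_{I'\cup i})=0$. So by \eqref{eq:drop}, the pullback to $\cQ_{I'}$ factors through a functional $\rho$ on $H^h(\cF'(-t)\otimes L_{d_i-e}\otimes\cM')$. By Lemma~\ref{keyLemma}(1), this module is the cokernel of multiplication by $s$ into $H^h(\cF(e-t)\otimes L_{d_i-e}\otimes\cM')$. Thus $\rho$ is a polynomial family of functionals on the last group, of degree $O(d^h)$, with $\ell_1^{(0)}\cdots\ell_e^{(0)}\rho=0$. Applying Lemma~\ref{keyLemma}(2) $e$ times gives $\rho=0$.
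\end{proof}

\section{Grids of hyperplanes}\label{sec:grids}

Fix $1\leq h\leq n-1$, $\Gamma\subseteq H^h(B)$ and $\mu>0$. In this section we assume the following.

\smallskip
$(\dagger)$ \emph{For infinitely many $d$ there is a nonzero class $\Phi$ of level $h$ on $B$ that kills $\Gamma$. It has at most $\mu d^h/h!$ factors, all active and of degree $d+O(1)$, and it is alternating in all but $o(d^h)$ of them.}

\subsection{A grid with few points}\label{sec:construction}
Fix $\eta>0$ with $(1+\eta)^h\leq2$, and $\epsilon>0$ with $(1+\eta)(1-\epsilon)>1$. We will choose integers $e_1\ll e_2\ll\cdots\ll e_h$, independent of $d$. Give each alternating factor weight $1$, and each other factor a constant weight greater than $2\mu e_1\cdots e_h$.

We construct nonzero classes $\phi_r$ of level $u=h+1-r$ on sheaves $B_r$, for $r=1,\dots,h+1$. The active set $I_r$ of $\phi_r$ has degrees $D_r+O(1)$ and weight at most $(\mu_r+o(1))D_r^u/u!$. We start with $\phi_1=\Phi$, $B_1=B$, $D_1=d$ and $\mu_1=\mu$.

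Given $\phi_r$ with $r\leq h$, apply Lemma~\ref{lem:lower} repeatedly with new generic forms. This gives sets $I_r=T_0\supseteq T_1\supseteq\cdots$ and nonzero classes $\phi^{(a)}=\ell_a^{T_a}\phi^{(a-1)}$ with active set $T_a$, for $a\leq(1-\epsilon)D_r$. There is an $a\leq(1-\epsilon)D_r-e_r$ such that
\[
\operatorname{weight}(T_a\setminus T_{a+e_r})\leq(1+\eta)\mu_re_r\frac{(D_r-a)^{u-1}}{(u-1)!}.
\]
Otherwise, summing over $a=0,e_r,2e_r,\dots$ would show that $I_r$ has weight at least $(1+\eta)(1-\epsilon-o(1))\mu_rD_r^u/u!$.

Rename $\ell_{a+1},\dots,\ell_{a+e_r}$ as $\ell_{r,1},\dots,\ell_{r,e_r}$, and let $s_r$ be their product. Put
\[
E=T_{a+e_r},\quad I_{r+1}=T_a\setminus E,\quad D_{r+1}=D_r-a,\quad\mu_{r+1}=(1+\eta)e_r\mu_r.
\]
We have $\phi^{(a+e_r)}=g_rs_r^E\phi^{(a)}$ for an operator $g_r$ acting on $I_{r+1}$. In particular $s_r^E\phi^{(a)}\neq0$. Let $\phi_{r+1}$ be the class $\psi$ of \eqref{eq:restrict} obtained from $\phi^{(a)}$, on $B_{r+1}=B_r(e_r)/s_rB_r$. It is nonzero by Lemma~\ref{lem:restrict}, once $e_r$ is large. Let $f_r=s_r^E\ell_a^{T_a}\cdots\ell_1^{T_1}$, so that $f_r\phi_r=s_r^E\phi^{(a)}$.

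For Theorem~\ref{thm:mainPn} we will use a \defi{variant}, in which $\phi_2$ and $f_1$ are replaced by $g_1\phi_2$ and $g_1f_1$. Lemma~\ref{lem:restrict} shows that $g_1\phi_2\neq0$. Everything in this section applies to the variant, except for the statement about alternation that follows.

Put $\phi=\phi_{h+1}$ and $f=f_1\cdots f_h$. After passing to a subfamily, $\phi$ has a constant number
\begin{equation}\label{eq:j}
j\leq(1+\eta)^h\mu\,e_1\cdots e_h
\end{equation}
of active factors, and the differences of their degrees are constant. By the choice of weights, $\phi$ is alternating in all of them.

Let $\Bbbk$ be the field generated by the coefficients of the forms $\ell_{r,a}$. Let $R$ be the graded $\Bbbk$-algebra of symmetric tensors in $\bigoplus_DS_D^{\otimes j}$. Thus $\operatorname{Proj}R=\Sym^j\PP^N$, and $R$ acts on the active factors of $\phi$.

A \defi{subgrid} is a product $\Sigma=\Sigma_1\times\cdots\times\Sigma_h$ with $\Sigma_r\subseteq\{1,\dots,e_r\}$. The \defi{cell} of $\alpha\in\Sigma$ is $\Pi_\alpha=X\cap V(\ell_{1,\alpha_1},\dots,\ell_{h,\alpha_h})$. Define $B_r^\Sigma$ in the same way as $B_r$, using only the forms indexed by $\Sigma$. Multiplication by the omitted forms gives maps $B_r^\Sigma\to B_r$ that commute with the connecting maps.

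Put $B^\Sigma=B_{h+1}^\Sigma$ and $\sigma=\sum|\Sigma_r|$, and let $\phi^\Sigma$ be the pullback of $\phi$ to $B^\Sigma$. This class kills the preimage $\Gamma^\Sigma$ of $\Gamma$ under the iterated connecting map $H^0(B^\Sigma)\to H^h(B)$. Note that $\Gamma^\Sigma$ contains the image of $H^0(X,B(\sigma))$.

\begin{lemma}\label{lem:faithful}
There are constants $b_r$, each depending only on $X,A,B,P,\mu,\eta,\epsilon$ and $e_1,\dots,e_{r-1}$, with the following property. Let $F\in S_t\otimes R$ be a fixed homogeneous element, and suppose that $|\Sigma_r|\geq t+b_r$ for all $r$. Then for $d\gg0$,
\[
F\phi^\Sigma=0\iff Ff\Phi=0.
\]
\end{lemma}

\begin{proof}
At stage $r$ there are at most $3\mu e_1\cdots e_{r-1}d^{h+1-r}$ active factors. Their degrees stay above $\epsilon^hd/2$ after we apply $F$ and all the $f_{r'}$. Let $b_r$ be the largest of the constants in (V3) for the finitely many sheaves $B_r^\Sigma$.

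Put $F_r=Ff_h\cdots f_r$ and $F_{h+1}=F$. If $F_{r+1}\phi_{r+1}$ vanishes on $B_{r+1}^\Sigma$, then $F_r\phi_r$ vanishes on $B_r^\Sigma$. This follows from \eqref{eq:restrict}, since the connecting map for $\Sigma$ is surjective by (V3). Descending on $r$ proves the forward implication.

Conversely, clear the denominators of $F$. Lemma~\ref{lem:restrict} shows that $F_r\phi_r=0$ implies $F_{r+1}\phi_{r+1}=0$. So $Ff\Phi=0$ implies $F\phi=0$, and hence $F\phi^\Sigma=0$.
\end{proof}

\subsection{Equations for the subscheme}
Let $\cN_t^\Sigma=\bigoplus H^0(B^\Sigma(-t)\otimes\cQ)$. Here $\cQ$ has the $j$ active factors of $\phi$, and we sum over simultaneous shifts of their degrees. Let $\overline\cN{}^\Sigma$ be the quotient of $\cN_0^\Sigma$ by the image of $\bigoplus\Gamma^\Sigma\otimes\mathbf V$. These are finitely generated $R$-modules by \eqref{eq:Z}, because $\cZ$ is finite over $\Sym^j\PP^N$. Once we fix the inactive factors, $\phi^\Sigma$ is a functional on a graded piece of $\overline\cN{}^\Sigma$, whose degree tends to infinity with $d$.

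\begin{prop}\label{prop:equations}
There is an integer $t_0$, depending only on $X,A,B,h,\mu$, with the following property. Suppose that $e_1\ll\cdots\ll e_h$. After passing to a subfamily, there are a homogeneous $g\in R$, a point $\fp\in\operatorname{Proj}R$, and homogeneous $F_1,\dots,F_v\in S_{t_0}\otimes R$ such that:
\begin{enumerate}[\rm(1)]
\item a homogeneous $p\in R$ satisfies $pgf\Phi=0$ for all large $d$ if and only if $p\in\fp$;
\item $F_igf\Phi=0$ for all $i$ and all large $d$;
\item over an algebraic closure $\KK$ of the residue field of $\fp$, the $F_i$ form a basis of a subspace $\sJ\subseteq S_{t_0}\otimes\KK$ of codimension less than $\binom{t_0+h+1}{h+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider an infinite subfamily and a homogeneous $g\in R$ such that $g\phi\neq0$ throughout the subfamily. The homogeneous $p$ with $pg\phi=0$ for all large $d$ generate an ideal. Choose the subfamily and $g$ so that this ideal $\fp$ is as large as possible. It is prime: if $p\notin\fp$, then $pg$ and a smaller subfamily give an ideal containing $\fp$, and therefore equal to $\fp$. It is not the irrelevant ideal, by finite generation. Lemma~\ref{lem:faithful} now gives (1).

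The point $\fp$ determines a zero-cycle $\sum m_yy$ of degree $j$ on $X_\KK$. Let $Z$ be the scheme defined by $\prod\mathfrak m_y^{m_y}$, and let $Z_\alpha$ be the union of its components that meet $\Pi_\alpha$.

\smallskip
{\bf A subgrid of light cells.} A point of $X$ lies on at most $n$ of the generic hyperplanes, and so on at most $2^n$ cells. Call a cell \defi{light} if $\sum_{y\in\Pi_\alpha}m_y\leq\beta$, where $\beta=\lceil2^{n+2}\mu\rceil$. By \eqref{eq:j}, at least half of the cells are light.

If a subset of $\prod_{r'\leq r}\{1,\dots,e_{r'}\}$ has density $\theta$, then at least $\theta e_r/2$ of its slices in the last coordinate have density at least $\theta/2$. At least a fraction $2^{-e_1\cdots e_{r-1}}$ of those slices coincide. By descending induction on $r$, there is a subgrid $\Sigma$ of light cells with
\[
|\Sigma_r|\geq2^{-h-1-e_1\cdots e_{r-1}}e_r.
\]
Renumber so that $\Sigma_r=\{1,\dots,|\Sigma_r|\}$.

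Choose $c$ so that $H^0(B(t))$ surjects, for all $t\geq c$, onto every scheme of fat points of total multiplicity at most $\beta$. Choose $t_0$ with
\[
\beta^n(t_0+c)^h<\binom{t_0+h+1}{h+1}.
\]
For $e_1\ll\cdots\ll e_h$, Lemma~\ref{lem:faithful} applies to $\Sigma$ with $t\leq t_0$.

\smallskip
{\bf Cayley--Bacharach.} Let $\kappa$ be a functional on $H^0(B^\Sigma|_Z)$ that kills $H^0(X,B(\sigma))$. Suppose that $F\in S_{t_0}\otimes\KK$ vanishes on $Z_\alpha$ for all $\alpha\in\Sigma$ with $|\alpha|<t_0+c$, where $|\alpha|=\sum\alpha_r$. This imposes at most $\beta^n(t_0+c)^h$ conditions on $F$. We claim that $F\kappa=0$.

For $0\leq\alpha_r\leq|\Sigma_r|$, put
\[
\kappa_\alpha=\Bigl(F\prod_r\prod_{\alpha_r<a\leq|\Sigma_r|}\ell_{r,a}\Bigr)\kappa.
\]
This is a functional on $B(|\alpha|-t_0)|_Z$ that kills global sections. It is zero if some $\alpha_r=0$. If $F\kappa\neq0$, choose $\alpha$ minimal with $\kappa_\alpha\neq0$. Then each $\ell_{r,\alpha_r}$ kills $\kappa_\alpha$, so $\kappa_\alpha$ is supported on $Z_\alpha$. If $|\alpha|\geq t_0+c$, it vanishes by the choice of $c$. Otherwise it vanishes by the choice of $F$. This proves the claim.

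\smallskip
{\bf Passing to the fiber.} Let $\mathcal T\subseteq X_\KK^j$ be the fiber over our zero-cycle, and put $\cZ_{\mathcal T}=\cZ\cap(X\times\mathcal T)$. Then $\cZ_{\mathcal T}\subseteq Z\times\mathcal T$. To see this, let $\lambda$ be an affine linear function on a chart containing $Z$. The product $\prod_i(\lambda(x)-\lambda(y_i))$ vanishes on $\cZ$. It is symmetric in the $y_i$, so on $X\times\mathcal T$ it equals $\prod_y(\lambda(x)-\lambda(y))^{m_y}$. These products generate the ideal of $Z$.

By \eqref{eq:Z}, a functional on the fiber of $\overline\cN{}^\Sigma$ at $\fp$ is therefore a functional on $H^0(B^\Sigma|_Z)\otimes\cO_{\mathcal T}$. Each of its coefficients is a $\kappa$ as above. Let $\sJ$ be the space of all $F\in S_{t_0}\otimes\KK$ for which $F:\cN^\Sigma_{t_0}\to\overline\cN{}^\Sigma$ is zero on the fibers at $\fp$. By the claim, $\sJ$ has the required codimension.

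The space $\sJ$ is defined over the residue field of $\fp$. Represent a basis by homogeneous $F_i\in S_{t_0}\otimes R$. After multiplying by an element outside $\fp$, we have $F_i\cN_{t_0}^\Sigma\subseteq\fp\overline\cN{}^\Sigma$. Then $F_ig\phi^\Sigma=0$ for large $d$, and Lemma~\ref{lem:faithful} gives (2).
\end{proof}

\section{Proofs of Theorems}\label{sec:proofs}

\begin{prop}\label{prop:vanishing}
If $(\dagger)$ holds, then $\mu\geq\gamma_h(B,\Gamma)$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:equations}, without the variant, and put $Y^+=X_\KK\cap V(\sJ)$. A subscheme of dimension greater than $h$ imposes at least $\binom{t_0+h+1}{h+1}$ conditions on $S_{t_0}$. So $\dim Y^+\leq h$. Moreover $Y^+$ belongs to a bounded family. Below, $C$ denotes constants depending only on that family and on $B$, and not on the $e_r$.

The field of definition of $\sJ$ has transcendence degree at most $C$ over $\CC$. So after we delete at most $C$ of the forms $\ell_{r,a}$, the rest are generic over that field. Let $\Sigma$ be the remaining subgrid. Then $\cG=B^\Sigma|_{Y^+}$ has finite length.

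By Lemma~\ref{lem:faithful}, the alternating classes $g\phi^\Sigma$ are killed by the $F_i$, and the elements of $R$ killing them for all large $d$ are those of $\fp$. Hence the alternating part of $\overline\cN{}^\Sigma/\sum F_i\cN_{t_0}^\Sigma$ has nonzero fiber at $\fp$. By \eqref{eq:Z}, this is also a fiber of the module built in the same way from $\cG$ over $\KK$. That module is therefore nonzero in all large degrees. So for $D\gg0$ there is a nonzero alternating class of level $0$ on $\cG$, with $j$ factors of degree $D$, that kills $\Gamma^\Sigma$.

Let $W\subseteq H^0(\cG)^*$ be the annihilator of the image of $\Gamma^\Sigma$. By \eqref{eq:top} and Theorem~\ref{thm:green}, there is a nonzero $\kappa\in W$ with
\begin{equation}\label{eq:length}
\operatorname{length}(\cO_X\cdot\kappa)=\dim(V_D\cdot\kappa)<j+\dim W.
\end{equation}

Let $s_1',\dots,s'_h$ be the products of the forms in $\Sigma_1,\dots,\Sigma_h$. Their Koszul complexes resolve $B^\Sigma$ on $X$ and $\cG$ on $Y^+$. Since the $e_r$ are large, all terms other than $B$ and $B|_{Y^+}$ have no higher cohomology, and $H^0(X,B(\sigma))\to H^0(Y^+,B(\sigma))$ is surjective. So $H^0(B^\Sigma)\to H^h(X,B)$ is surjective, and
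\[
H^0(\cG)/H^0(X,B(\sigma))\cong H^h(Y^+,B).
\]
Thus $\dim W\leq C$, and $\kappa$ comes from a nonzero functional $w$ on $H^h(Y^+,B)$ that kills the image of $\Gamma$.

By Serre duality, $w$ is a homomorphism $B|_{Y^+}\to\omega$, where $\omega=\mathcal Ext^{N-h}(\cO_{Y^+},\omega_{\PP^N})$. Its image is $B|_Y$ for a subscheme $Y\subseteq Y^+$ of pure dimension $h$, and $w$ factors through $H^h(Y,B)$. So $\Gamma\to H^h(Y,B)$ is not surjective. Spreading out and specializing to $\CC$, we get $\deg Y\geq\gamma_h(B,\Gamma)$.

The cells of $\Sigma$ meet $Y^+$ in disjoint finite sets, at points where $Y^+$ is Cohen--Macaulay of dimension $h$. There local duality identifies $\kappa$ with the reduction of $w$ modulo $(s'_1,\dots,s'_h)$. Delete at most $C$ more forms, so that the rest are generic over the field of definition of $(\sJ,w)$. The equations of each remaining cell then form a regular sequence on $\omega/w(B)$. So the reduction of $w$ at that cell has image $B|_{Y\cap\Pi_\alpha}$, of length $\deg Y$. With \eqref{eq:j} and \eqref{eq:length} this gives
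\[
\gamma_h(B,\Gamma)\prod_r(e_r-C)\leq(1+\eta)^h\mu\prod_re_r+C.
\]
Let the $e_r$ tend to infinity, and then let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:vanishing} gives the lower bound. For the upper bound, let $Y$ be an $h$-dimensional subscheme such that $\Gamma\to H^h(Y,B)$ is not surjective. Put $m=h^0(Y,L_d)$, which is $\deg Y\cdot d^h/h!+O(d^{h-1})$.

For $d\gg0$, the bundle $M_d|_Y$ surjects onto the kernel of $H^0(Y,L_d)\otimes\cO_Y\to L_d|_Y$. This kernel has rank $m-1$ and determinant $L_d^{-1}|_Y$. We obtain maps
\[
H^h\bigl(X,B\otimes L_d\otimes\textstyle\bigwedge^{m-1}M_d\bigr)\to H^h\bigl(Y,B\otimes L_d\otimes\bigwedge^{m-1}M_d\bigr)\to H^h(Y,B).
\]
The first is surjective by (V1) for $I_Y\otimes B$, and the second because $\dim Y=h$. The composite sends $\Gamma\otimes\bigwedge^mV_d$ into the image of $\Gamma$. So the map in the theorem is not surjective for this $m$.
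\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:varieties}]
Part (1) follows from \eqref{eq:koszul} and Theorem~\ref{thm:main} with $\Gamma=0$. Under the hypotheses of (2),
\[
K_{p,q}(X,B;L_d)=\ker\Bigl(H^q\bigl(B\otimes\textstyle\bigwedge^{p+q}M_d\bigr)\to H^q(B)\otimes\bigwedge^{p+q}V_d\Bigr).
\]
Put $m=r_d+1-p-q$, so that $\bigwedge^{p+q}M_d^*\cong L_d\otimes\bigwedge^{m-1}M_d$. By Serre duality, the kernel is dual to the cokernel of the map in Theorem~\ref{thm:main} for the line bundle $\omega_X\otimes B^{-1}$, with $h=n-q$ and $\Gamma=H^{n-q}(\omega_X\otimes B^{-1})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Np}]
For $d\gg0$ the embedding is projectively normal, and (V1) shows that the rows $q\geq3$ vanish for $p=O(d)$. This gives (1). For (2), the top cohomology of an $(n-1)$-dimensional subscheme depends only on its divisorial part $D$. The cokernel of $H^{n-1}(\omega_X)\to H^{n-1}(\omega_X|_D)$ is dual to $H^0(\cO_X(D))/\CC$.
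\end{proof}

We turn to projective space. Put $h=q-1$ and $k=b+h+2$. A hypersurface of degree $k$ in $\PP^{h+1}$ has Hilbert function
\[
\chi_h(d)=\binom{d+h+1}{h+1}-\binom{d-k+h+1}{h+1}=\sum_{a=0}^{k-1}\binom{d-a+h}{h}
\]
for $d\geq k$. We have $\chi_0=k$ and $\chi_h(d)-\chi_h(d-1)=\chi_{h-1}(d)$. We also note that
\begin{equation}\label{eq:degree}
Y\subseteq\PP^n,\quad\dim Y=h\geq1,\quad H^h(\cO_Y(t))\neq0\quad\Longrightarrow\quad\deg Y\geq t+h+2.
\end{equation}
Indeed, take $t$ maximal and cut with general hyperplanes. This yields a finite scheme of length $\deg Y$ that fails to impose independent conditions on forms of degree at least $t+h$.

We first treat classes supported near a linear space. Write $S=S'[z_1,\dots,z_{n-h}]$ with $S'=\CC[x_0,\dots,x_h]$.

\begin{lemma}\label{lem:supported}
Fix $t_0$, and let $Y^+\subseteq\PP^n$ be defined by $(z)^{t_0}$. For $d\gg0$, a nonzero alternating class of level $h$ on $\cO_{Y^+}(b)$, with factors of degree $d$, has at least $\chi_h(d)$ factors.
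\end{lemma}

\begin{proof}
We use \eqref{eq:top}. The space $H^h(\cO_{Y^+}(b))$ has a basis of Laurent monomials $z^cx^{-\gamma}$ of degree $b$, with $|c|<t_0$ and all $\gamma_i\geq1$. Its dual is
\[
W=\bigoplus_{k-1\leq|c|<t_0}S'_{|c|-k+1}\,z^{-c},
\]
on which $S$ acts as on inverse polynomials in $z$. In particular we may assume $t_0\geq k$. Since $(z)^{t_0}$ acts as zero, we may replace $S_d$ by $V=(S/(z)^{t_0})_d$, at the cost of decreasing the number $m$ of factors. Let $V^a\subseteq V$ be the part of degree $a$ in $z$, and put $\nu_a=\binom{d-a+h}{h}$.

Suppose that $0\neq\Psi\in\bigwedge^mV^*\otimes W$ has $\partial\Psi=0$ and $m<\chi_h(d)$. The derivations $z_i\,\partial/\partial x_l$ commute and act nilpotently on $\ker\partial$. So we may assume that they kill $\Psi$. We grade $\bigwedge^mV^*$ by the numbers $n_a$ of factors in each $(V^a)^*$.

\smallskip
{\bf Finding a component.} Every nonzero $w\in W$ has pole order at least $k-1$. So $w,zw,\dots,z^{k-1}w$ are independent over $S'$ for a general linear combination $z$ of the $z_i$. Hence $\dim(V^{\leq s}\cdot w)\geq\nu_0+\cdots+\nu_s$ for $s<k$.

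The part of $\Psi$ that maximizes $n_0+\cdots+n_{k-1}$ is killed by the Koszul differential of $V^{\leq k-1}$. Within it, the part that maximizes $n_0+\cdots+n_{k-2}$ is killed by that of $V^{\leq k-2}$, and so on. Applying Theorem~\ref{thm:green} at each step, we find a nonzero component of $\Psi$ with
\begin{equation}\label{eq:partial}
n_0+\cdots+n_s\geq\nu_0+\cdots+\nu_s-C\qquad(0\leq s<k),
\end{equation}
where $C$ is independent of $d$.

Write $\Psi=\sum u_c(x)z^{-c}$. A basis element $z^cx^{-\gamma}$ with $|c|\geq k$ is a nonzero multiple of the image of another basis element under some $z_i\,\partial/\partial x_l$. By the invariance of $\Psi$, we can move this derivation onto $\bigwedge^mV$. This changes each sum in \eqref{eq:partial} by at most one. After at most $t_0$ such moves, we find that some $u_c$ with $|c|=k-1$ has a nonzero component $\xi$ satisfying \eqref{eq:partial}, with a larger $C$. This $u_c$ is independent of $x$.

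\smallskip
{\bf Each fiber contains $k$ points.} For $x\in\CC^{h+1}\setminus0$, let $I_x$ be the kernel of the evaluation $V\to G=\CC[z]/(z)^{t_0}$. Choose a splitting $V=I_x\oplus G$. The part of $\Psi(x)$ with exactly $i$ factors in $G^*$ is killed by the Koszul differential of $G$. So its coefficients are functionals on $G\otimes G^{\otimes i}$ that vanish on the product of the ideals of the $i$ diagonals.

Modulo this product, every polynomial is congruent to one of degree less than $i$ in the variables of the first copy of $G$. But $u_c=0$ for $|c|\leq k-2$. Hence this part is zero for $i<k$. As $I_x$ is graded by degree in $z$, it follows that $\xi$ has at least $k$ factors in the annihilator $I_x^\perp$.

\smallskip
{\bf Averaging.} Give $V=\bigoplus S'_{d-|c|}z^c$ a $U(h+1)$-invariant metric in which these summands are orthogonal. Let $p_x$ be the orthogonal projection of $V^*$ onto $I_x^\perp$. We have just shown that
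\[
\Bigl\langle\xi,\sum_{i=1}^mp_x^{(i)}\xi\Bigr\rangle\geq k\|\xi\|^2.
\]
By Schur's lemma, the average of $p_x$ over the unit sphere is $1/\nu_a$ on $(V^a)^*$. Therefore $\sum_an_a/\nu_a\geq k$.

On the other hand, \eqref{eq:partial} and $\sum n_a\leq\nu_0+\cdots+\nu_{k-1}-1$ give, by summation by parts,
\[
\sum_a\frac{n_a}{\nu_a}-k\leq-\frac1{\nu_{t_0-1}}+C\Bigl(\frac1{\nu_{t_0-1}}-\frac1{\nu_0}\Bigr).
\]
The right side is negative for $d\gg0$, since $\nu_{t_0-1}/\nu_0\to1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mainPn}]
By \eqref{eq:koszul}, we must show that the least number of factors of a nonzero alternating class of level $h$ on $\cO(b)$ is $\chi_h(d)$. A hypersurface of degree $k$ in a $\PP^{h+1}$ gives such a class, by the proof of Theorem~\ref{thm:main}. We prove the lower bound by induction on $h$.

\smallskip
{\bf Each lowering removes at least $\chi_{h-1}(d)$ factors.} Let $\phi\neq0$ be a class of level $h$ on $\cO(b)$ that is alternating in its active set $I$, with degrees $d$ and $|I|\leq\chi_h(d)$. We claim that for $d\gg0$, the set $J=I\setminus T$ of Lemma~\ref{lem:lower} has $|J|\geq\chi_{h-1}(d)$.

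Otherwise $|J|=O(d^{h-1})$ for infinitely many $d$. By \eqref{eq:degree}, $\gamma_h(\cO(b+1))\geq k+1$. Apply Proposition~\ref{prop:vanishing} with $\mu=k+\frac12$. It shows that for large $d$, there is no nonzero class of level $h$ on $\cO(b+1)$ with the degrees of $\ell^T\phi$ that is alternating in $T$. So in \eqref{eq:restrict}, taken with $s=\ell$ and $E=T$, the map $\delta$ is surjective on the part alternating in $T$. Hence $\psi\neq0$.

Now $\psi$ is a class of level $h-1$ on $\cO_{\PP^{n-1}}(b+1)$, alternating in $J$. The restriction of $M_d$ to $\PP^{n-1}$ is the sum of the kernel bundle of $\PP^{n-1}$ and a trivial bundle. For $h\geq2$, the induction hypothesis gives $|J|\geq\chi_{h-1}(d)$. For $h=1$, the class $\psi$ kills $H^0(\cO(b+1))$, so $H^1(\PP^{n-1},\bigwedge^{|J|}M_d(k-2))\neq0$. Regularity then gives $|J|\geq k$. This proves the claim.

Thus the inequality $|I|<\chi_h(d)$ is preserved by lowering, as long as the degree stays above a fixed bound.

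\smallskip
{\bf Descending to a fixed degree.} Suppose that for infinitely many $d$ there is a nonzero alternating class $\Phi$ with fewer than $\chi_h(d)$ factors. Apply Proposition~\ref{prop:equations} to the variant of \S\ref{sec:construction}, with $\Gamma=0$ and $\mu=k+1$. Then $f_1\Phi$ is the result of successive lowerings. Its active set $E$ is alternating, of some degree $d'\geq\epsilon d$, and $|E|<\chi_h(d')$.

The operators $f_2,\dots,f_h$ and the ring $R$ act only on factors outside $E$. So by (V2), $\Phi_1=gf\Phi$ is a class with active set $E$ that satisfies (1) and (2) of Proposition~\ref{prop:equations}.

Let $\mathbb G$ be the Grassmannian of $v$-dimensional subspaces of $S_{t_0}$, with tautological subbundle $\mathcal S$. The maximal minors of $(F_1,\dots,F_v)$ define a homomorphism $\bigoplus_iH^0(\cO_{\mathbb G}(i))\to R$, and one of these minors lies outside $\fp$. Fix $i\geq1$. Letting $H^0(\cO_{\mathbb G}(i))$ act on $\Phi_1$, we obtain a class $\Theta$ with values in $H^0(\cO_{\mathbb G}(i))^*$. It is nonzero for infinitely many $d$.

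The standard sections generating $\mathcal S(1)\subseteq S_{t_0}\otimes\cO_{\mathbb G}(1)$ are contractions of the Pl\"ucker vector. They map to $R$-linear combinations of $F_1,\dots,F_v$. So they kill $\Theta$.

Fix a large degree $D$, independent of $i$ and $d$. Lower the vector-valued class $\Theta$ repeatedly until its active factors have degree $D$. By (V2), the relations above persist. The result has $m<\chi_h(D)$ active factors, and some value of $m$ occurs for infinitely many $i$. For this $m$, put $K(t)=H^h(\cO(D+t)\otimes\bigwedge^{m-1}M_D)$. We conclude that
\[
K(b-t_0)\otimes\mathcal S\longrightarrow K(b)\otimes\cO_{\mathbb G}
\]
is not surjective. Indeed, if it were, the generating sections of $\mathcal S(1)$ would give a surjection onto $K(b)\otimes H^0(\cO_{\mathbb G}(i))$ for $i\gg0$.

\smallskip
{\bf Degenerating the support.} The locus where this map fails to be surjective is closed, nonempty and $GL_{n+1}$-stable. So it contains a Borel-fixed subspace $\sJ_0\subseteq S_{t_0}$, where we order the variables with the $z_i$ first. The codimension of $\sJ_0$ is less than $\binom{t_0+h+1}{h+1}$, so $\sJ_0$ contains a monomial in the last $h+2$ variables. Being Borel-fixed, it then contains all monomials of degree $t_0$ in $z_1,\dots,z_{n-h}$.

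Therefore $K(b)/(z)^{t_0}K(b-t_0)\neq0$. By (V1), the dual of this quotient is the space of alternating classes of level $h$ on $\cO_{Y^+}(b)$ with $m$ factors of degree $D$, where $Y^+=V((z)^{t_0})$. For $D$ large this contradicts Lemma~\ref{lem:supported}.
\end{proof}

\section{Examples}\label{sec:examples}

We first return to the surfaces of degree $13$ from the introduction. If $X$ is very general, the Noether--Lefschetz theorem shows that every effective divisor is cut out by a hypersurface. A plane section has degree $13$, has positive genus, and moves in a pencil. So $\cO_X(d)$ satisfies $N_p$ up to $p=13d+o(d)$, and its linear strand has length $r_d-13d+o(d)$.

The Fermat surface has a plane section consisting of $13$ lines. Any three of them form a plane cubic. By \eqref{eq:degree}, no curve of smaller degree has $H^1(\cO_C)\neq0$. So here $N_p$ holds only up to $p=3d+o(d)$.

\begin{example}
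Every curve on an abelian variety $X$ has positive genus. So $A^d$ satisfies $N_p$ up to $p=d\cdot\min_C(A\cdot C)+o(d)$, where $C$ runs over all integral curves in $X$.
\end{example}

\begin{example}
On $\PP^n$ with $B=\cO(b)$ and $b\geq0$, a linear subspace of dimension $n-q$ carries nonzero top cohomology of $\cO(-n-1-b)$. So $\gamma'_{n-q}(\omega\otimes B^{-1})=1$, and row $q$ ends at $r_d-d^{n-q}/(n-q)!+o(d^{n-q})$ for $1\leq q\leq n-1$. This agrees to first order with the right endpoint conjectured in \cite{EL12}.
\end{example}

\end{document}
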